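# LINEAR VARIANCE OF LONGEST COMMON SUBSEQUENCES OVER LARGE ALPHABETS

Claude

*Autonomous unpublished manuscript*

We study the length of a longest common subsequence of two independent random words of $n$ letters. Waterman conjectured that its variance grows linearly in $n$. We prove the conjecture for every letter distribution whose largest probability is below an absolute constant, and in particular for uniform letters on every sufficiently large alphabet. Instead of relying on a dominant letter, we project the length on a finitely dependent martingale that counts nearby repetitions. Small alphabets, including the fair coin, are not covered.

**1. Introduction.** The longest common subsequence is a basic measure of similarity between words; see [1, 6, 9] and [14]. The size of its fluctuations for independent words is needed to decide whether an observed similarity is significant. Chvátal and Sankoff [6] suggested that the variance is $o(n^{2/3})$ for words of length $n$. Steele [13] proved that it is $O(n)$, and Waterman [14] conjectured that the true order is $n$.

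Linear lower bounds are known under special assumptions. Lember and Matzinger [10] treated binary words in which one letter is very rare, and Houdré and Ma [8] treated finite alphabets with one dominant letter. Bonetto and Matzinger [4] allowed a letter that occurs in only one word, and Amsalu, Houdré and Matzinger [2] inserted long runs into the words. To our knowledge, the conjecture has not been proved for uniform letters on an alphabet of any size. In that case no single letter is correlated with the length, by symmetry.

The goal of this paper is to prove the conjecture whenever no letter is too frequent. Let $\mathcal A$ be a finite or countable alphabet, and let $X_1,X_2,\ldots,Y_1,Y_2,\ldots$ be independent and identically distributed (i.i.d.) letters with $\mathbf P(X_1=a)=p_a$. Let $L(x,y)$ be the length of a longest common subsequence of $X_1\cdots X_x$ and $Y_1\cdots Y_y$, and put

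$$L_n=L(n,n),\qquad q=\sum_{a\in\mathcal A}p_a^2,\qquad s=q^{-1/2}.\tag{1.1}$$

Note that $q\le\max_ap_a\le\sqrt q$.

Our approach has parallels in the spectral theory of Shao and Wu [12]. They analyze a nonlinear function of i.i.d. innovations through projection operators, comparison with a version in which some innovations are altered, and reduction to finitely dependent blocks. Here the letters are the innovations, and similar tools are used to obtain a lower bound. The statistic on which we project counts coincidences at lags $1,\ldots,d$, so it is a categorical analogue of a lag window estimate at frequency zero. No theorem of [12] is needed.

We use the following notation. Positions in the first word are called *rows* and positions in the second *columns*. An *alignment* is a finite set of pairs $(i_1,j_1),\ldots,(i_w,j_w)$, strictly increasing in both coordinates; its elements are called *matches*. It is *valid* for the words $U,V$ if $U_{i_t}=V_{j_t}$ for all $t$, and *optimal* if it is valid and of maximal size. Fix an enumeration of all alignments and let $\pi(U,V)$ be the first optimal one. For $\mathcal D\subset\mathcal A$ write $p(\mathcal D)=\sum_{a\in\mathcal D}p_a$. Let $\|\xi\|=(\mathbf E\xi^2)^{1/2}$, $\mathcal F_i=\sigma(X_1,\ldots,X_i)$ and $\mathcal P_i\xi=\mathbf E(\xi|\mathcal F_i)-\mathbf E(\xi|\mathcal F_{i-1})$. The letters $c,C$ denote positive absolute constants. Terms written $O(1)$ may depend on $(p_a)$ but not on $n$.

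Section 2 states the variance bound and its consequence for the order of the fluctuations. Section 3 introduces the projections and reduces the bound to two propositions. Section 4 gives examples. The remaining proofs are in the Appendix.

**2. Order of the fluctuations.** For uniform letters on $k$ symbols, Kiwi, Loebl and Matoušek [9] showed that $\sqrt k\,\lim_n\mathbf EL_n/n\to2$ as $k\to\infty$. The constant 2 comes from the longest increasing subsequence of a random permutation, which has Tracy–Widom fluctuations [3]. If the events $X_i=Y_j$ are replaced by independent ones, the fluctuations are of order $n^{1/3}$ [11]. One might therefore expect a sublinear variance for large alphabets. The next theorem shows that this is not so.

THEOREM 2.1. *There are absolute constants $p_0,c>0$ such that, if $\max_ap_a\le p_0$, then*

$$c\,q^{3/2}\le\liminf_{n\to\infty}\frac{\operatorname{var}(L_n)}{n}\le\limsup_{n\to\infty}\frac{\operatorname{var}(L_n)}{n}\le6\,q^{1/2}.\tag{2.1}$$

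The lower bound is the new part. The upper bound is a standard use of the Efron–Stein inequality.

COROLLARY 2.1. *Under the condition of Theorem* 2.1, *there is $\varepsilon>0$ such that*

$$\inf_{b\in\mathbf R}\mathbf P(|L_n-b|\ge\varepsilon\sqrt n)\ge\varepsilon\qquad\text{for all large }n.\tag{2.2}$$

*Moreover, for each $r>0$, $n^{-r/2}\mathbf E|L_n-\mathbf EL_n|^r$ is bounded away from $0$ and $\infty$ for large $n$.*

PROOF. Changing one letter changes $L_n$ by at most 1. The bounded differences inequality [5] gives $\mathbf P(|L_n-\mathbf EL_n|\ge t)\le2e^{-t^2/n}$, and the upper bounds on the moments follow. Let $L_n'$ be an independent copy of $L_n$. By (2.1) and the Paley–Zygmund inequality for $(L_n-L_n')^2$, there is $\varepsilon>0$ with $\mathbf P(|L_n-L_n'|\ge2\varepsilon\sqrt n)\ge2\varepsilon$ for large $n$. This implies (2.2), which gives the lower bounds on the moments. □

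REMARK 2.1. The constant $p_0$ produced by the proof is extremely small. Waterman's conjecture for uniform letters on a small alphabet, such as two or four letters, is not settled here.

REMARK 2.2. A linear lower bound on the variance is the hypothesis of the central limit theorem stated by Houdré and Işlak [7] for finite alphabets. Theorem 2.1 verifies that hypothesis when $\max_ap_a\le p_0$. We do not use their theorem, and we prove nothing about the limit law or the convergence of $\operatorname{var}(L_n)/n$.

**3. Projections on local statistics.** The lower bounds in [2, 4, 8] and [10] come from a random local change that has a biased effect on the length. We follow the same principle, but express the bias as a covariance. It is convenient first to adjust the lengths of the words slightly.

LEMMA 3.1. *Let $N=n+\lceil s\rceil$. There are $m,m'\in[n,N]$ such that*

$$\mathbf EL(m,m')-\mathbf EL(m-1,m')\ge\frac1{16s}.$$

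Fix such $m,m'$ for each $n$ and write $L=L(m,m')$. Since $0\le L-L_n\le2\lceil s\rceil$, the ratios $\operatorname{var}(L)/n$ and $\operatorname{var}(L_n)/n$ have the same lower limit.

Let $L^{(i)}$ be the length of a longest common subsequence after $X_i$ is deleted, and let $\Delta_i=L-L^{(i)}\in\{0,1\}$. Call row $i$ *essential* if $\Delta_i=1$. Equivalently, every optimal alignment uses row $i$. Deleting a letter from an i.i.d. word leaves an i.i.d. word, so Lemma 3.1 gives

$$\mathbf P(\Delta_i=1)\ge\frac1{16s},\qquad1\le i\le m.\tag{3.1}$$

LEMMA 3.2. *For $i\le m$ let $\xi_i$ be bounded and $\mathcal F_i$-measurable. Then*

$$\Big\{\sum_{i=1}^m\mathbf E(\Delta_i\mathcal P_i\xi_i)\Big\}^2\le\operatorname{var}(L)\sum_{i=1}^m\|\mathcal P_i\xi_i\|^2.\tag{3.2}$$

PROOF. Given all the letters except $X_i$, the variable $\mathcal P_i\xi_i$ has mean zero and $L^{(i)}$ is constant. Hence $\mathbf E(L\,\mathcal P_i\xi_i)=\mathbf E(\Delta_i\mathcal P_i\xi_i)$. The martingale $T=\sum_i\mathcal P_i\xi_i$ has mean zero and variance $\sum_i\|\mathcal P_i\xi_i\|^2$. Apply the Cauchy–Schwarz inequality to $\operatorname{cov}(L,T)$. □

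We make two choices of $\xi_i$. The first is the indicator of a set of letters that seldom produce matches.

PROPOSITION 3.1. *Let $\mathcal D\subset\mathcal A$ and $q_{\mathcal D}=\sum_{a\in\mathcal D}p_a^2$. If $\kappa:=p(\mathcal D)\sqrt q/16-3\sqrt{q_{\mathcal D}}>0$, then $\liminf_n\operatorname{var}(L_n)/n\ge4\kappa^2$.*

The second choice is the indicator that $X_i$ repeats one of the preceding $d$ letters. Put

$$M=10^5,\qquad\mathcal B=\{a\in\mathcal A:\ q/M\le p_a\le Mq\}.\tag{3.3}$$

For uniform letters $\mathcal B=\mathcal A$.

PROPOSITION 3.2. *There are absolute constants $s_0$ and $c$ such that, if $s\ge s_0$ and $p(\mathcal B)\ge M^{-2}$, then $\liminf_n\operatorname{var}(L_n)/n\ge cq^{3/2}$.*

The idea behind Proposition 3.2 is as follows. Consecutive matches are typically about $s$ rows apart. If $d$ is a small multiple of $s$, a repeated letter can usually be replaced by its earlier copy, so it is seldom essential. The difficulty is to rule out that optimal alignments often use both copies. We do this in boxes of size $s^2\log s$ times a small constant, where many letters are still absent and can be used for relabeling (Lemma A.3).

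PROOF OF THEOREM 2.1. Since $q\le\max_ap_a$, we can choose $p_0$ so that $s\ge s_0$. If $p(\mathcal B)\ge M^{-2}$, the lower bound is Proposition 3.2.

Otherwise let $\mathcal D=\{a:p_a\le Mq\}$. By Markov's inequality $p(\mathcal D)\ge1-1/M\ge1/2$. Also

$$q_{\mathcal D}\le q/M+Mq\,p(\mathcal B)\le2q/M.$$

So $\kappa\ge\sqrt q\,(1/32-3\sqrt{2/M})\ge\sqrt q/64$, and Proposition 3.1 gives the lower bound $q/1024\ge q^{3/2}/1024$.

For the upper bound, the Efron–Stein inequality [5] bounds $\operatorname{var}(L_n)$ by the sum, over all $2n$ letters, of the mean squared loss from deleting that letter. Essential rows and columns are used by every optimal alignment, so this sum is at most $2\mathbf EL_n$. Lemma A.1 below, applied to single matches, gives $\mathbf EL_n\le3n\sqrt q+5$. □

**4. Applications.** The condition of Theorem 2.1 involves only the largest letter probability, so it is immediate to check.

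EXAMPLE 4.1. For uniform letters on $k\ge1/p_0$ symbols,

$$c\,k^{-3/2}n\le\operatorname{var}(L_n)\le7k^{-1/2}n$$

for all large $n$, with a smaller absolute constant $c$. In particular the variance is not $o(n^{2/3})$. The edit distance with insertions and deletions equals $2n-2L_n$, so its variance is also of order $n$.

EXAMPLE 4.2. The theorem covers the Zipf law $p_a\propto a^{-\alpha}$, $1\le a\le k$, for $0\le\alpha\le1$ and large $k$. It also covers the geometric law $p_a=\vartheta(1-\vartheta)^{a-1}$, $a\ge1$, for $\vartheta\le p_0$.

EXAMPLE 4.3. Take any nondegenerate letter law, and compare two words by matching nonoverlapping blocks of $t$ letters. The largest block probability is $(\max_ap_a)^t$. Hence the variance is linear for every sufficiently large fixed $t$.

## APPENDIX

This Appendix proves Lemma 3.1 and Propositions 3.1 and 3.2.

**A.1. Proof of Lemma 3.1.** Let $\ell=\lceil s\rceil\le2s$ and $Z=\sum_{i,j\le\ell}\mathbf 1_{X_i=Y_j}$. Then $\mathbf EZ=\ell^2q\ge1$. Since $\sum_ap_a^3\le q/s$ and $\ell-1\le s$,

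$$\mathbf EZ^2=\mathbf EZ+2\ell^2(\ell-1)\sum_ap_a^3+\ell^2(\ell-1)^2q^2\le3\mathbf EZ+(\mathbf EZ)^2.$$

So $\mathbf EL_\ell\ge\mathbf P(Z>0)\ge(\mathbf EZ)^2/\mathbf EZ^2\ge1/4$. Concatenating alignments gives $\mathbf EL_{n+\ell}-\mathbf EL_n\ge1/4$.

Pass from $(n,n)$ to $(n+\ell,n+\ell)$ in $2\ell$ unit steps. One of these steps raises $\mathbf EL(\cdot,\cdot)$ by at least $1/(8\ell)\ge1/(16s)$. Since $\mathbf EL(x,y)=\mathbf EL(y,x)$, we may assume that this step is in the first coordinate. □

**A.2. Proof of Proposition 3.1.** We need a form of the first moment argument of [6]. Consider two independent i.i.d. words of lengths at most $N$. A *box* is a product $I\times J$ of a nonempty interval of rows and a nonempty interval of columns. Boxes $I_t\times J_t$ form a *chain* if $I_t$ lies entirely before $I_{t+1}$ and $J_t$ lies entirely before $J_{t+1}$ for every $t$.

LEMMA A.1. *For $x,y\ge1$ let $\mathcal E_{x,y}$ be a set of pairs of words of lengths $x$ and $y$, and suppose that*

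$$\sum_{x,y}\mathbf P\{(X_1\cdots X_x,\,Y_1\cdots Y_y)\in\mathcal E_{x,y}\}\le\theta.$$

*Mark the box $I\times J$ if its two subwords form a pair in $\mathcal E_{|I|,|J|}$. Then the largest number $W$ of marked boxes in a chain satisfies $\mathbf EW\le3N\sqrt\theta+5$.*

PROOF. A chain of $w$ boxes is determined by their first rows, their first columns and their shapes. The boxes of a chain involve disjoint sets of letters, so they are marked independently. Hence

$$\mathbf P(W\ge w)\le\binom Nw^2\theta^w\le(eN\sqrt\theta/w)^{2w}.$$

For $w\ge3N\sqrt\theta$ this is at most $(e/3)^{2w}$, and $\sum_{w\ge1}(e/3)^{2w}<5$. □

The same count, applied to single matches in words of lengths $x$ and $y$, gives

$$\mathbf P\{L(x,y)\ge w\}\le(e^2xyq/w^2)^w.\tag{A.1}$$

PROOF OF PROPOSITION 3.1. Let $\xi_i=\mathbf 1_{X_i\in\mathcal D}$, so that $\sum_i\|\mathcal P_i\xi_i\|^2\le m/4$. Any optimal alignment uses all essential rows. Therefore $\sum_i\Delta_i\xi_i$ is at most the largest number of matches with letters in $\mathcal D$ that form a chain. By Lemma A.1 with $\theta=q_{\mathcal D}$ and by (3.1),

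$$\sum_{i=1}^m\mathbf E(\Delta_i\mathcal P_i\xi_i)\le3N\sqrt{q_{\mathcal D}}+5-\frac{m\,p(\mathcal D)}{16s}=-\kappa n+O(1).$$

Now apply Lemma 3.2. □

**A.3. Proof of Proposition 3.2.** Assume throughout that $p(\mathcal B)\ge M^{-2}$. Then

$$\#\mathcal B\ge s^2/M^3.\tag{A.2}$$

Define

$$\delta=(3584M^4)^{-3},\qquad d=\lfloor\delta s\rfloor,\qquad R=\Big\lfloor\frac{s^2\log s}{20M}\Big\rfloor.\tag{A.3}$$

Since $M$ and $\delta$ are absolute constants, "for large $s$" will always mean for $s$ above an absolute constant. Let

$$\mathcal S_i=\mathcal B\cap\{X_l:\max(1,i-d)\le l<i\},\qquad\xi_i=\mathbf 1_{X_i\in\mathcal S_i},\qquad w_i=p(\mathcal S_i).$$

Then

$$\mathcal P_i\xi_i=\xi_i-w_i,\qquad\mathbf E(\xi_i|\mathcal F_{i-1})=w_i\le dMq.\tag{A.4}$$

We need three lemmas. The first says that few consecutive matches are in nearby rows.

LEMMA A.2. *For independent i.i.d. words of lengths at most $N$, let $H$ be the maximum, over valid alignments, of the number of $t$ with $i_{t+1}-i_t\le\delta s$. Then $\mathbf EH\le7\delta^{1/3}N/s+10$.*

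PROOF. Put $v=\delta^{-1/3}s$. At most $N/v=\delta^{1/3}N/s$ indices $t$ have $j_{t+1}-j_t>v$.

For each remaining index, consider the box $[i_t,i_{t+1}]\times[j_t,j_{t+1}]$. The first letters of its two subwords agree, and so do the last letters. For a given shape this has probability $q^2$, and there are at most $\delta sv$ possible shapes. The boxes with $t$ even form a chain, as do those with $t$ odd. Apply Lemma A.1 to each chain with $\theta=\delta svq^2=\delta^{2/3}q$. □

For words $U,V$, call a match $(i',j')\in\pi(U,V)$ a *repeat* if $U_{i'}\in\mathcal B$ and $\pi(U,V)$ contains a match $(i,j)$ with $i'-d\le i<i'$ and $U_i=U_{i'}$. Call the pair $(U,V)$ *bad* if it has at least 200 repeats.

The next lemma is the main step. Its proof is a switching argument. The idea of exploiting boxes in which letters are seldom reused also underlies the comparison with random permutations in [9].

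LEMMA A.3. *Let $U,V$ be independent i.i.d. words of lengths $x,y\ge1$ with $x+y\le R$. For large $s$,*

$$\mathbf P\{(U,V)\text{ is bad}\}\le Cs^{-20}.$$

PROOF. Let $G$ be the set of pairs $(U,V)$ with the following properties.

(a) At least $s^{1.8}$ letters of $\mathcal B$ occur in neither word.

(b) Every valid alignment has at most $s^{1.1}$ matches.

(c) Every valid alignment has at most $s^{0.6}$ matches in any $d$ consecutive rows.

A letter $a\in\mathcal B$ is absent with probability at least $(1-Mq)^R\ge e^{-2MqR}\ge s^{-0.1}$. By (A.2), the expected number of absent letters is at least $s^{1.9}/M^3\ge2s^{1.8}$. Changing one letter changes this number by at most 1. The bounded differences inequality shows that (a) fails with probability at most $\exp(-2s^{3.6}/R)$.

Next, $R^2q\le s^2\log^2s$ and $dRq\le s\log s$. By (A.1), property (b) fails with probability at most $\exp(-s^{1.1})$, and (c) fails with probability at most $R\exp(-s^{0.6})$. Thus $\mathbf P(G^c)\le s^{-20}$ for large $s$.

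Let $r=200$ and let $\mathcal H$ be the set of bad pairs in $G$. For $(U,V)\in\mathcal H$, take the first $r$ repeats of $\pi=\pi(U,V)$. Choose distinct letters $b_1,\ldots,b_r\in\mathcal B$ that are absent from both words. Replace both letters of the $l$th repeat by $b_l$, for $l=1,\ldots,r$, and call the result $(U',V')$ an *image* of $(U,V)$.

The letter $b_l$ occurs exactly once in each new word, at the $l$th repeat. Hence $U'_i=V'_j$ implies $U_i=V_j$. Every alignment valid for $(U',V')$ is therefore valid for $(U,V)$, and $\pi$ is still valid. It follows that

$$\pi(U',V')=\pi(U,V).\tag{A.5}$$

By (a), each pair in $\mathcal H$ has at least $(s^{1.8}/2)^r$ distinct images. An image differs from the original in $2r$ letters, and the old and new letters all lie in $\mathcal B$. So its probability is at least $M^{-4r}$ times that of the original.

Conversely, fix an image $(U',V')$. By (A.5), it determines the alignment $\pi$ of each of its preimages. By (b) and (c), this alignment contains at most $s^{1.7}$ pairs of matches whose rows differ by at most $d$. A preimage is determined by $r$ such pairs, each consisting of a relabeled match and an earlier match with the same original letter. Indeed, we recover the preimage by visiting the relabeled matches in increasing order and copying the letter of the earlier match, which by then has its original value. Hence $(U',V')$ has at most $s^{1.7r}$ preimages in $\mathcal H$.

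Summing the probability of the image over all pairs consisting of an element of $\mathcal H$ and one of its images, we get

$$\mathbf P(\mathcal H)\,(s^{1.8}/2)^rM^{-4r}\le s^{1.7r}.$$

Thus $\mathbf P(\mathcal H)\le(2M^4s^{-0.1})^{200}=Cs^{-20}$. □

We return to the words $X_1\cdots X_m$ and $Y_1\cdots Y_{m'}$. Let $D$ be the number of essential rows $i'$ for which there is an essential row $i\in[i'-d,i'-1]$ with $X_i=X_{i'}\in\mathcal B$.

LEMMA A.4. *For large $s$,*

$$\mathbf ED\le\frac{CNq}{\sqrt{\log\log s}}+O(1).$$

PROOF. We cut an optimal alignment into boxes, a device that goes back at least to [1]. Represent the alignment by a lattice path from $(0,0)$ to $(m,m')$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. The diagonal steps are those from $(i-1,j-1)$ to $(i,j)$, where $(i,j)$ is a match.

Cut the path into $h$ consecutive pieces, so that the displacement $(x,y)$ of each piece has $x+y\le R$, and $x+y\ge R-1$ for all but the last piece. Then

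$$h\le\frac{2N}{R-1}+1.\tag{A.6}$$

Let $(u_t,v_t)$, $0\le t\le h$, be the endpoints of the pieces, and put $I_t=(u_{t-1},u_t]$ and $J_t=(v_{t-1},v_t]$. The products $I_t\times J_t$ that are nonempty form a chain containing all the matches. In each of these boxes, replace the matches by the alignment $\pi$ of its two subwords. The concatenation is again optimal, so it uses every essential row.

Let $i'$ be counted in $D$, with partner $i\in I_t$. There are two cases.

*Case* (i): $i'\in I_t$. Both rows are used by the alignment $\pi$ of the box $I_t\times J_t$, so the match in row $i'$ is a repeat there. A box that is not bad contributes fewer than 200 such rows, and a bad box contributes at most $R$.

Let $W$ be the largest number of bad boxes with $|I|+|J|\le R$ in a chain. By Lemma A.3, Lemma A.1 applies with $\theta=CR^2s^{-20}\le s^{-14}$. Hence

$$\mathbf EW\le3Ns^{-7}+5.\tag{A.7}$$

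*Case* (ii): $i'\notin I_t$. Then $u_t<i'\le u_t+d$ and $\xi_{i'}=1$. For $1\le u\le m$ put

$$Z_u=\sum_{u<l\le\min(u+d,m)}\xi_l.$$

Since $d^2Mq\le M\delta^2\le1$, successive conditioning in (A.4) gives, for every positive integer $z$,

$$\mathbf P(Z_u\ge z)\le\binom dz(dMq)^z\le\frac1{z!}.\tag{A.8}$$

The number of rows in this case is at most $hz+d\sum_{u=1}^m\mathbf 1_{Z_u\ge z}$.

Combining the two cases with (A.6)–(A.8), we obtain

$$\mathbf ED\le(200+z)\Big(\frac{2N}{R-1}+1\Big)+R(3Ns^{-7}+5)+\frac{dN}{z!}.$$

Take $z=\lceil\log s/\sqrt{\log\log s}\,\rceil$. For large $s$ we have $z!\ge s^4$, $R\le s^3$ and

$$\frac{200+z}{R-1}\le\frac{Cq}{\sqrt{\log\log s}}.$$

The lemma follows, since $q=s^{-2}$. □

PROOF OF PROPOSITION 3.2. Put $\lambda=dq/(M^3s)$. We estimate separately the two terms in $\mathbf E(\Delta_i\mathcal P_i\xi_i)=\mathbf E(\Delta_i\xi_i)-\mathbf E(\Delta_iw_i)$.

*The term with $w_i$.* Let $i>d$ and reveal $X_{i-d},\ldots,X_{i-1}$ in turn. For large $s$, each of them is an element of $\mathcal B$ not yet seen in this window with conditional probability at least $M^{-2}-dMq\ge M^{-2}/2$. So $\#\mathcal S_i$ stochastically dominates a binomial variable with parameters $d$ and $M^{-2}/2$. Since $w_i\ge(q/M)\,\#\mathcal S_i$, the Chernoff bound gives, for large $s$,

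$$\mathbf P\Big(w_i<\frac{dq}{4M^3}\Big)\le\exp\Big(-\frac d{16M^2}\Big)\le\frac1{32s}.$$

Together with (3.1), this yields

$$\sum_{i=1}^m\mathbf E(\Delta_iw_i)\ge(m-d)\,\frac{dq}{4M^3}\cdot\frac1{32s}=\frac{\lambda n}{128}+O(1).\tag{A.9}$$

*The term with $\xi_i$.* Suppose that $\Delta_{i'}\xi_{i'}=1$ and that $i'$ is not counted in $D$. Then for some row $i\in[i'-d,i'-1]$ the event

$$A_{i,i'}=\{\Delta_i=0,\ \Delta_{i'}=1,\ X_i=X_{i'}\in\mathcal B\}$$

occurs. Let $\pi^{(i)}$ be the alignment $\pi$ of the pair of words obtained by deleting $X_i$.

On $A_{i,i'}$, the alignment $\pi^{(i)}$, read in the original indices, is optimal for the full words. So it uses row $i'$. It also uses some row strictly between $i$ and $i'$. Otherwise we could move its match from row $i'$ to row $i$ and obtain an optimal alignment that avoids $i'$.

In the indices of the shortened word, $\pi^{(i)}$ therefore has a match in row $i'-1$ whose preceding match is at most $d$ rows away. This property does not depend on $X_i$. Its probability is a number $g(i'-1)$ that does not depend on $i$, because the shortened pair of words has the same law for every $i$. Given all the other letters, the event $X_i=X_{i'}\in\mathcal B$ has probability at most $Mq$. Hence

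$$\mathbf P(A_{i,i'})\le Mq\,g(i'-1).$$

By Lemma A.2, $\sum_lg(l)\le7\delta^{1/3}N/s+10$. Also $7M\delta^{1/3}=1/(512M^3)$ by (A.3). Summing over $i'$ and over the at most $d$ values of $i$, we get

$$\sum_{i,i'}\mathbf P(A_{i,i'})\le\frac{\lambda n}{512}+O(1).$$

For large $s$ we have $\lambda\ge\delta q/(2M^3)$, so Lemma A.4 gives $\mathbf ED\le\lambda n/512+O(1)$. Therefore

$$\sum_{i=1}^m\mathbf E(\Delta_i\xi_i)\le\frac{\lambda n}{256}+O(1).\tag{A.10}$$

*Conclusion.* By (A.9) and (A.10),

$$\sum_{i=1}^m\mathbf E(\Delta_i\mathcal P_i\xi_i)\le-\frac{\lambda n}{256}+O(1).$$

By (A.4), $\sum_i\|\mathcal P_i\xi_i\|^2\le m\,dMq$. Lemma 3.2 now gives

$$\liminf_{n\to\infty}\frac{\operatorname{var}(L_n)}n\ge\frac{\lambda^2}{256^2\,dMq}=\frac{dq^2}{256^2M^7}\ge\frac{\delta}{2\cdot256^2M^7}\,q^{3/2}.$$

This proves the proposition. □
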